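\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Euc}{g_{\mathrm{Euc}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sys}{sys}

\title[Quantitative Mass-Capacity Rigidity]
{Quantitative Mass-Capacity Rigidity for Asymptotically Flat Manifolds with Arbitrary Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

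\begin{document}

\begin{abstract}
We prove stability of the mass-capacity inequality, at the optimal rate, for asymptotically flat manifolds with arbitrary ends in every dimension \(n\ge3\). Let \(u\) be the capacity minimizer and let \(\delta>0\) be the deficit. After removal of a set with boundary area at most \(C(n)\delta^{(n-1)/(n-2)}\), the metric \(u^{4/(n-2)}g\) converges to Euclidean space in the measured Gromov--Hausdorff sense as \(\delta\to0\). In dimension three the area can be taken to be at most \((16\pi+o(1))\delta^2\), and the constant is sharp. The same estimates hold for the positive mass theorem, where they establish to leading order a bound conjectured by Ilmanen.
\end{abstract}

\maketitle

\section{Introduction}

The mass-capacity inequality first appeared in Bray's proof of the Riemannian Penrose inequality \cite[Theorem~8]{Bray}. Bi and Zhu~\cite{BZ} extended it to manifolds whose other ends are merely complete, and determined the equality case for spin manifolds. Using the positive mass theorem of Brendle and Wang~\cite{BW}, Bi~\cite[Theorem~1.1]{Bi} then showed, in every dimension and with no spin assumption, that equality makes the manifold harmonically conformal to a Euclidean domain. We show that the deficit in the inequality controls the distance to this model at the optimal rate.

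The closest earlier results concern stability of the positive mass theorem. Huisken and Ilmanen~\cite[Section~9]{HI} conjectured that asymptotically flat three-manifolds with nonnegative scalar curvature and masses \(m_i\to0\) converge to \(\R^3\) after removal of sets \(Z_i\) with \(|\partial Z_i|\to0\). Ilmanen further conjectured that one can achieve \(|\partial Z_i|\le16\pi m_i^2\); see \cite[Conjecture~1.2]{DS}. Dong and Song~\cite{DS} proved the first conjecture, with a bound for \(|\partial Z_i|/m_i^2\) that diverges arbitrarily slowly. Dong~\cite[Theorem~1.2]{Dong} obtained qualitative stability of Bray's inequality for three-manifolds bounded by a connected horizon. Wang and Zhang~\cite{WZ} extended the Dong--Song theorem to all dimensions. They remove area \(C(m/\varepsilon)^{(n-1)/(n-2)}\) to reach metric distortion \(O(\sqrt\varepsilon)\), so convergence again costs an unbounded factor. In all of these works every end is asymptotically flat.

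We use the conventions of \cite{Bi}. An \emph{asymptotically flat manifold with arbitrary ends} is a triple \((M^n,g,E)\), \(n\ge3\), where \((M,g)\) is connected, complete and without boundary, and \(E\) is an end. We require coordinates \(x\) identifying \(E\) with the exterior of a ball, in which
\[
g_{ij}-\delta_{ij}=O_2(r^{-\tau}),\qquad r=|x|,\qquad \tau>\frac{n-2}{2},\qquad R_g\in L^1(E).
\]
The notation \(O_k(r^\mu)\) includes the bounds \(O(r^{\mu-j})\) for derivatives of order \(j\le k\). The mass and the capacity of \(E\) are
\[
\begin{aligned}
m_E(g)&:=\frac{1}{2(n-1)|\Sph^{n-1}|}\lim_{r\to\infty}\int_{S_r}(\partial_jg_{ij}-\partial_ig_{jj})\nu^i\,d\sigma,\\
\mathfrak c_E(g)&:=\frac{1}{(n-2)|\Sph^{n-1}|}\inf_\psi\int_M|\nabla\psi|^2d\mu_g.
\end{aligned}
\]
Here \(\psi\) ranges over smooth functions that agree with the characteristic function of \(E\) outside a compact set. Minimizing sequences converge to a harmonic function \(u\) with \(0<u\le1\) and \(u=1-\mathfrak c_E(g)r^{2-n}+o_2(r^{2-n})\) on \(E\) \cite[Corollary~2.2]{BZ}. Put
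\[
\bar g:=u^{\frac4{n-2}}g,\qquad\text{so that}\qquad m_E(\bar g)=m_E(g)-2\mathfrak c_E(g).
\]
The mass-capacity inequality says that \(m_E(\bar g)\ge0\) when \(R_g\ge0\). In general \(\bar g\) is incomplete.

An \emph{exterior region} is a closed connected domain \(\Omega\subset M\) with smooth compact boundary that differs from \(E\) by a relatively compact set. Thus \(\partial\Omega\) separates the infinity of \(E\) from all other ends. We write \(d_\Omega\) for the distance defined by paths inside \(\Omega\).

\begin{theorem}\label{thm:main}
For every \(n\ge3\) there are \(C,k>0\) with the following property. Let \((M^n,g,E)\) be an asymptotically flat manifold with arbitrary ends and \(R_g\ge0\). Let \(\hat g\) be either \(\bar g\) or \(g\), and let \(\kappa>m_E(\hat g)\). Measure lengths, areas and volumes in \(M\) with \(\hat g\).
\begin{enumerate}
\item[(i)] There are a smooth function \(\eta:\R^n\to[0,\infty)\) tending to zero at infinity and an embedding \(Y:\{\eta<1\}\to M\), which identifies neighborhoods of infinity in \(\R^n\) and in \(E\), such that
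\begin{equation}\label{eq:chart}
e^{-\eta}\Euc\le Y^*\hat g\le e^{\eta}\Euc,\qquad\int_{\R^n}|\nabla\eta|^2\le C\kappa.
\end{equation}
\item[(ii)] Let \(0<\varepsilon<1\) and \(\ell:=C\varepsilon^{-k}\kappa^{1/(n-2)}\). There are an exterior region \(\Omega\), an open set \(G\subset\{\eta<\varepsilon\}\) with \(Y(G)\subset\Omega\), and a smooth map \(X:\Omega\to\R^n\) with \(X\circ Y=\mathrm{id}\) on \(G\), such that, for all \(p,q\in\Omega\),
\begin{gather}
|\partial\Omega|\le C\kappa^{\frac{n-1}{n-2}},\label{eq:area}\\
\bigl|d_\Omega(p,q)-|X(p)-X(q)|\bigr|\le\varepsilon|X(p)-X(q)|+\ell,\label{eq:distance}\\
|\R^n\setminus G|+\vol(\Omega\setminus Y(G))\le\ell^n.\label{eq:volume}
\end{gather}
\item[(iii)] If \(n=3\), the region in \textup{(ii)} can be chosen with \(|\partial\Omega|\le(1+\varepsilon)16\pi\kappa^2\).
\end{enumerate}
\end{theorem}

For \(\hat g=\bar g\), only the deficit \(m_E(g)-2\mathfrak c_E(g)\) enters, and the mass may be arbitrarily large. The powers of \(\kappa\) in \eqref{eq:chart} and \eqref{eq:area} and the constant \(16\pi\) are optimal; see Remark~\ref{rem:optimal}. Since \eqref{eq:area} does not deteriorate as \(\varepsilon\to0\), we obtain convergence with no loss in the area bound.

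\begin{corollary}\label{cor:convergence}
Let \((M_i^n,g_i,E_i)\) and \(\hat g_i\) be as in Theorem~\ref{thm:main}, and suppose that \(0<\delta_i:=m_{E_i}(\hat g_i)\to0\). There are exterior regions \(\Omega_i\) with
\[
|\partial\Omega_i|\le C(n)\,\delta_i^{\frac{n-1}{n-2}}
\]
such that \((\Omega_i,d_{\Omega_i},\vol,p_i)\) converges to \(\R^n\) in the pointed measured Gromov--Hausdorff topology for all choices of \(p_i\in\Omega_i\). If \(n=3\), one can take
\[
|\partial\Omega_i|\le16\pi\delta_i^2+O(\delta_i^{2+\alpha})
\]
for an absolute constant \(\alpha>0\).
\end{corollary}

With \(\hat g_i=g_i\), this is Ilmanen's bound up to a term of higher order. We have not removed that term, so his conjecture in its exact form is not proved here. Nor do we determine the best constant in \eqref{eq:area} for \(n\ge4\).

Letting \(\kappa\to0\) recovers the rigidity theorem of \cite{Bi}, without the Schoen--Yau Liouville theorem; see Section~\ref{sec:equality}. The proof also gives a sharp remainder term in the inequality itself. Let \(\sys_E(\hat g)\) be the infimum of \(|\partial\Omega|_{\hat g}\) over all exterior regions.

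\begin{theorem}\label{thm:systole}
Let \((M^n,g,E)\) be as in Theorem~\ref{thm:main}, with \(3\le n\le7\). Then
\[
m_E(g)\ge2\mathfrak c_E(g)+\frac12\left(\frac{\sys_E(\bar g)}{|\Sph^{n-1}|}\right)^{\frac{n-2}{n-1}},
\qquad
m_E(g)\ge\frac12\left(\frac{\sys_E(g)}{|\Sph^{n-1}|}\right)^{\frac{n-2}{n-1}}.
\]
\end{theorem}

The second bound is the inequality in the mass-systole conjecture \cite[Conjecture~1.4]{BZ}, which Zhu~\cite{ZhuPenrose} proved for \(M\) diffeomorphic to \(\R^3\setminus\{0\}\).

For \(n\ge4\), our coordinates are minimal graphs of linear growth. This idea is due to Wang and Zhang~\cite{WZ}. Their conformal change of the graph metric may destroy completeness on an arbitrary end, so we flatten \(E\) and apply the spectral theorem of \cite{BW} to the graph itself. For \(n=3\), we follow Dong and Song~\cite{DS} in using the harmonic coordinates of Bray, Kazaras, Khuri, and Stern~\cite{BKKS}. The strategy of cutting along level sets of a defect function also comes from \cite{DS}.

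To obtain \eqref{eq:area}, we do not remove the whole set where the defect exceeds \(\varepsilon\). We split it into a part with very small boundary and a part inside boundedly many balls of radius \(\kappa^{1/(n-2)}\). The second part changes distances by a bounded amount, and may be kept. For (iii), we cut along a surface of small prescribed mean curvature and make that surface minimal by a conformal change of small mass. The Penrose inequality then bounds its area.

\section{Almost isometric coordinates}

By scaling, we assume until Section~\ref{sec:proofs} that
\[
\kappa=1,\qquad\text{so that}\qquad m_E(\hat g)<1.
\]
The letter \(C\) denotes constants depending only on \(n\). We shrink \(E\) so that \(\overline E\) is an exterior region.

\subsection{Defect functions}

For a metric \(\gamma\) and a nonnegative symmetric two-tensor \(\gamma'\), let \([\gamma':\gamma]\) be, at each point, the least \(a\in[0,\infty]\) with \(e^{-a}\gamma\le\gamma'\le e^a\gamma\). The function \(\min\{1,[\gamma':\gamma]\}\) is locally Lipschitz, with gradient at most \(C|\nabla^\gamma\gamma'|\).

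A \emph{defect pair} for \(\gamma\) consists of a locally Lipschitz function \(\xi:M\to[0,1]\) and a smooth map \(X\) from an open set containing \(\{\xi<1\}\) to \(\R^n\), such that:
\begin{enumerate}
\item[(a)] \(\{\xi<1\}\setminus E\) is relatively compact;
\item[(b)] \(\xi\to0\) and \(X-x=o_1(r)\) at infinity in \(E\);
\item[(c)] \([X^*\Euc:\gamma]\le\xi\) on \(\{\xi<1\}\).
\end{enumerate}
Its \emph{energy} is \(\int_M|\nabla\xi|^2d\mu_\gamma\). Suppose that \(\gamma'\) is another metric and that \(a:=[\gamma':\gamma]\) tends to zero at infinity in \(E\). With \(\xi':=\min\{1,\xi+a\}\), the pair \((X,\xi')\) is a defect pair for both metrics, and
\begin{equation}\label{eq:change}
\int_M|\nabla\xi'|^2\le C\int_M|\nabla\xi|^2d\mu_\gamma+C\int_{\{a<1\}}|\nabla a|^2.
\end{equation}
The first and last integrals may be taken in either metric, because the two are comparable on \(\{a<1\}\).

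\begin{lemma}\label{lem:chart}
Suppose that \(\hat g\) has a defect pair \((X,\xi)\) of energy at most \(C\). Then Theorem~\ref{thm:main}\textup{(i)} holds, with \(X\circ Y=\mathrm{id}\) and \(\xi\circ Y\le\eta\).
\end{lemma}
\begin{proof}
The map \(X\) is a local diffeomorphism on \(\{\xi<1\}\) and is proper on \(\{\xi\le3/4\}\). Hence \(X^{-1}(y)\cap\{\xi\le3/4\}\) is finite for each \(y\in\R^n\). List the values of \(\xi\) on this set with multiplicity, append two copies of \(3/4\), and let \(\xi_1(y)\le\xi_2(y)\) be the two smallest entries.

Fix \(y_0\), and let \(Y_j\) be the local inverses of \(X\) through the points of this set over \(y_0\). By properness, near \(y_0\) the functions \(\xi_1,\xi_2\) are the two smallest among the functions \(\min\{\xi\circ Y_j,3/4\}\) and two copies of \(3/4\). They are therefore locally Lipschitz, and almost everywhere
\[
|\nabla\xi_i|^2(y)\le C\sum_{X(p)=y,\ \xi(p)<3/4}|\nabla\xi|^2(p).
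\]
The area formula and (c) give \(\int_{\R^n}|\nabla\xi_i|^2\le C\).

By (a) and (b), for large \(|y|\) the set above consists of a single point, which lies far out in \(E\). Thus
\[
\eta_0:=4\max\{\xi_1,\tfrac34-\xi_2\}
\]
tends to zero at infinity. Where \(\eta_0<1\), we have \(\xi_1<1/4\) and \(\xi_2>1/2\), so \(y\) has exactly one preimage \(Y(y)\) with \(\xi<1/4\). Locally \(Y\) is one of the \(Y_j\). It is consequently a smooth embedding, and \([Y^*\hat g:\Euc]\le\xi\circ Y\le\eta_0\).

Finally, use a partition of unity and mollification to choose a smooth \(\eta_1\) with \(|\eta_1-\eta_0|\le e^{-|y|^2}\) and \(\|\nabla(\eta_1-\eta_0)\|_{L^2}\le1\). Take \(\eta:=\eta_1+e^{-|y|^2}\).
\end{proof}

To pass from \(\hat g\) to a complete metric, we use the approximation in \cite{BZ,Bi}.

\begin{lemma}\label{lem:complete}
There is a complete metric \(\gamma\ge\hat g\), conformal to \(\hat g\) and asymptotically flat on \(E\), such that \([\gamma:\hat g]\to0\) at infinity in \(E\) and
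\[
R_\gamma\ge0,\qquad m_E(\gamma)<1,\qquad\int_M|\nabla[\gamma:\hat g]|_{\hat g}^2\,d\mu_{\hat g}\le1.
\]
\end{lemma}
\begin{proof}
If \(\hat g=g\), take \(\gamma=g\). Otherwise consider \(g_t:=(t+(1-t)u)^{4/(n-2)}g\) for \(0<t<1\). This metric is complete, has nonnegative scalar curvature, dominates \(\bar g\), and has mass \(m_E(\bar g)+2t\mathfrak c_E(g)\). We have \([g_t:\bar g]=\frac4{n-2}\log(1-t+t/u)\), and hence
\[
\int_M|\nabla[g_t:\bar g]|_{\bar g}^2\,d\mu_{\bar g}=\frac{16}{(n-2)^2}\int_M\frac{t^2|\nabla u|_g^2}{(t+(1-t)u)^2}\,d\mu_g.
\]
The integrand on the right is at most \(|\nabla u|_g^2\) and tends to zero pointwise as \(t\to0\). So \(\gamma=g_t\) works for small \(t\).
\end{proof}

\subsection{Minimal graphs}

The following statement is \cite[Theorem~1.5]{BW}, in the case of weight one and mass zero.

\begin{theorem}[Brendle--Wang]\label{thm:BW}
Let \(\Gamma\) be a complete Riemannian manifold of dimension \(n\ge4\). Suppose that on one end the metric is \(\delta_{ij}+O_j(r^{2-n-\beta})\) to every order \(j\), for some \(\beta>0\). Let \(Q>0\) be smooth on \(\Gamma\), with \(Q=O_j(r^{-n-\beta})\) on that end to every order. Then there is a smooth function \(\psi\), constant near infinity in that end and vanishing outside the union of the end and a compact set, such that
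\[
\int_\Gamma\left(|\nabla\psi|^2+\tfrac12R_\Gamma\psi^2\right)<\int_\Gamma Q\psi^2.
\]
\end{theorem}

\begin{proposition}\label{prop:graphs}
If \(n\ge4\), then \(\hat g\) has a defect pair of energy at most \(C\).
\end{proposition}
\begin{proof}
By \eqref{eq:change}, it suffices to treat the metric \(\gamma\) of Lemma~\ref{lem:complete}. Decrease its decay rate so that \((n-2)/2<\tau\le(n-1)/2\). Note that \(\tau>1\).

\smallskip\noindent\emph{Step 1.} For large \(\rho\), use a cutoff on \(A_\rho:=\{\rho\le r\le2\rho\}\) to construct a metric \(\gamma_\rho\) equal to \(\gamma\) off \(\{r>\rho\}\) and to \(\Euc\) on \(\{r\ge2\rho\}\). Then \(\gamma_\rho-\Euc=O_2(r^{-\tau})\), uniformly in \(\rho\). Up to \(O(r^{-2\tau-2})\), the scalar curvature is the divergence of the ADM integrand. Therefore, as \(\rho\to\infty\),
\begin{equation}\label{eq:annulus}
\int_{A_\rho}R_{\gamma_\rho}d\mu_{\gamma_\rho}=-2(n-1)|\Sph^{n-1}|m_E(\gamma)+o(1),\qquad\sup_{A_\rho}|R_{\gamma_\rho}|=O(\rho^{-\tau-2}).
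\end{equation}
Outside \(A_\rho\) we have \(R_{\gamma_\rho}\ge0\).

\smallskip\noindent\emph{Step 2.} Fix \(a\in\{1,\ldots,n\}\). We solve the minimal graph equation
\[
\mathcal P(f):=\left(\gamma_\rho^{ij}-\frac{f^if^j}{1+|\nabla f|^2}\right)\nabla_i\nabla_jf=0
\]
on \(M\), with barriers modeled on \cite[Section~3]{WZ}. For \(r\ge r_0\), set
\[
b(r):=\frac{2^{n+1}r_0^\tau}{\tau-1}r^{1-\tau},\qquad f^\pm:=\lambda(x^a\pm b).
\]
Since \(|b'|\le2^{n+1}\) and \(\Delta_{\R^n}b=-2^{n+1}(n-1-\tau)r_0^\tau r^{-\tau-1}\),
\[
\pm\mathcal P(f^\pm)\le2^{n+1}\lambda r_0^\tau r^{-\tau-1}\left(-\frac{n-1}2+C\lambda^2+O(r_0^{-\tau})\right).
\]
Fix \(\lambda=\lambda(n)\in(0,1)\) small and \(r_0\) large, independently of \(\rho\), so that the right side is negative. Since \(b(r_0)-b(2r_0)>3r_0\), we can choose \(c\) with
\[
b(2r_0)+2r_0<c<b(r_0)-r_0.
\]
Define \(F^+\) to be \(\lambda c\) off \(\{r>r_0\}\), \(\min\{\lambda c,f^+\}\) for \(r_0\le r\le2r_0\), and \(f^+\) for \(r\ge2r_0\). Define \(F^-\) in the same way using \(-\lambda c\), \(f^-\) and a maximum. Then \(F^-\le F^+\) are a continuous subsolution and supersolution on all of \(M\). The Dirichlet problem is solvable on small geodesic balls, and solutions obey an interior gradient estimate \cite{Spruck}. Perron's method therefore gives a smooth solution \(f\) with \(F^-\le f\le F^+\).

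On rescaled balls in \(E\), the gradient estimate and the interior H\"older estimate for the gradient control the coefficients of \(\mathcal P\). Linear estimates for \(f-\lambda x^a\) then give
\begin{equation}\label{eq:graph-decay}
f-\lambda x^a=O_1(r^{1-\tau}),\qquad\text{uniformly in }\rho.
\end{equation}
On \(\{r\ge2\rho\}\), take linear coordinates \(y\) that are orthonormal for \(\Euc+\lambda^2(dx^a)^2\). There \(f-\lambda x^a\) tends to zero and solves a linear equation with no lower order terms, whose coefficients tend to those of \(\Delta_y\). For large \(|y|\), the function \(|y|^{5/2-n}\) is a supersolution. Thus \(f-\lambda x^a=O_j(r^{5/2-n})\) for every \(j\), with constants depending on \(\rho\).

The graph \(\Gamma:=(M,\gamma_\rho+df\otimes df)\) is complete. By the last estimate, it satisfies the hypothesis of Theorem~\ref{thm:BW} with \(\beta=1/2\).

\smallskip\noindent\emph{Step 3.} Let \(\Theta:=(1+|\nabla f|_{\gamma_\rho}^2)^{-1/2}\), with limit \(\Theta_\infty\le1\) in \(E\). Let \(\mathrm{II}=\Theta\Hess_{\gamma_\rho}f\) be the second fundamental form of \(\Gamma\subset M\times\R\). The Jacobi equation for \(\Theta\) and the Gauss equation give the Schoen--Yau identity \cite{SY}
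\[
R_\Gamma=R_{\gamma_\rho}+|\mathrm{II}|^2+2\Theta^{-1}\Delta_\Gamma\Theta.
\]
Let \(\psi\) be any function with the support properties in Theorem~\ref{thm:BW}. Write \(\psi=\Theta\varphi\), let \(\varphi_\infty\) be the limit of \(\varphi\) in \(E\), and set \(\mathcal E:=\int_\Gamma\Theta^2|\nabla\varphi|^2\). Integration by parts gives
\begin{equation}\label{eq:ground-state}
\int_\Gamma\left(|\nabla\psi|^2+\tfrac12R_\Gamma\psi^2\right)=\mathcal E+\frac12\int_\Gamma\left(R_{\gamma_\rho}+|\mathrm{II}|^2\right)\Theta^2\varphi^2.
\end{equation}
There is no boundary term, since \(\nabla\Theta=O(r^{1/2-n})\).

By \eqref{eq:graph-decay} and Hardy's inequality outside a ball,
\begin{equation}\label{eq:hardy}
\int_{\{r\ge\rho\}}r^{-2}(\varphi-\varphi_\infty)^2dx\le C\mathcal E.
\end{equation}
Together with the Poincar\'e inequality, this gives \(\int_K\psi^2\le C_{K,\rho}(\varphi_\infty^2+\mathcal E)\) for each compact \(K\subset\Gamma\). Summing a partition of unity with sufficiently small coefficients, we obtain a function \(Q\) as in Theorem~\ref{thm:BW}, independent of \(\psi\), with
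\begin{equation}\label{eq:Q}
\int_\Gamma Q\psi^2\le\rho^{-1}(\varphi_\infty^2+\mathcal E).
\end{equation}

On \(A_\rho\) we have \(d\mu_\Gamma=\Theta^{-1}d\mu_{\gamma_\rho}\) and \(\Theta=\Theta_\infty+O(\rho^{-\tau})\). By \eqref{eq:annulus} and \eqref{eq:hardy}, replacing \(\Theta\varphi^2\) by \(\Theta_\infty\varphi_\infty^2\) in \(\int_{A_\rho}R_{\gamma_\rho}\Theta\varphi^2d\mu_{\gamma_\rho}\) causes an error
\[
O(\rho^{n-2-2\tau})\varphi_\infty^2+O(\rho^{\frac{n-2}2-\tau})|\varphi_\infty|\mathcal E^{1/2}+O(\rho^{-\tau})\mathcal E.
\]
Now take the function \(\psi\) supplied by Theorem~\ref{thm:BW}. From \eqref{eq:annulus}, \eqref{eq:ground-state} and \eqref{eq:Q},
\[
\mathcal E+\frac12\int_\Gamma|\mathrm{II}|^2\Theta^2\varphi^2<(n-1)|\Sph^{n-1}|\Theta_\infty m_E(\gamma)\varphi_\infty^2+o(1)(\varphi_\infty^2+\mathcal E).
\]
For large \(\rho\), the strict inequality forces \(\varphi_\infty\ne0\). Normalizing \(\varphi_\infty=1\), we conclude that
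\begin{equation}\label{eq:graph-energy}
\int_\Gamma\Theta^2\left(|\nabla\varphi|^2+|\mathrm{II}|^2\varphi^2\right)\le C.
\end{equation}

\smallskip\noindent\emph{Step 4.} Let \(f^a,\varphi_a\) be the functions obtained for the index \(a\), all with the same large \(\rho\). Set
\[
X:=\lambda^{-1}(f^1,\ldots,f^n),\qquad\xi:=\min\Bigl\{1,[X^*\Euc:\gamma_\rho]+2\sum_a|1-\varphi_a|\Bigr\}.
\]
This is a defect pair for \(\gamma_\rho\); condition (a) holds because \(\xi=1\) wherever \(\varphi_1=0\). On \(\{\xi<1\}\) we have \(\varphi_a>1/2\) and \(|\nabla f^a|\le2\). There each graph metric is comparable to \(\gamma_\rho\), and
\[
|\nabla\xi|\le C\sum_a\left(|\Hess f^a|+|\nabla\varphi_a|\right).
\]
So \eqref{eq:graph-energy} bounds the energy by \(C\). The function \([\gamma:\gamma_\rho]\) has Dirichlet integral \(O(\rho^{n-2-2\tau})\), and \eqref{eq:change} completes the proof.
\end{proof}

\section{Conformal deformation to a minimal boundary}

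\subsection{A Robin problem}

The mean curvature \(H\) of the boundary of an exterior region is computed with the normal \(\nu\) pointing into the region. Thus large coordinate spheres have \(H>0\). Set \(a_n:=2(n-1)/(n-2)\), and note that \(a_n>2\). Test functions on an exterior region need not vanish on its boundary.

\begin{lemma}\label{lem:robin}
Let \(\Omega\) be an exterior region with an asymptotically flat metric \(\gamma\), and let \(\Sigma:=\partial\Omega\). Suppose that \(R_\gamma\ge0\), that \(H\ge0\), and that for some \(\theta<a_n\),
\begin{equation}\label{eq:trace}
\int_\Sigma H\varphi^2\le\theta\int_\Omega|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
Then there is a harmonic function \(w\ge1\), tending to one at infinity, such that \(w^{4/(n-2)}\gamma\) has nonnegative scalar curvature and minimal boundary. Both \(\int_\Omega|\nabla w|^2\) and the increase in mass are at most \(C(n,\theta)\int_\Sigma H\).
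\end{lemma}
\begin{proof}
By \eqref{eq:trace}, the functional
\[
a_n\int_\Omega|\nabla\varphi|^2-\int_\Sigma H(\varphi^2+2\varphi)
\]
is coercive and strictly convex on the completion of \(C_c^\infty(\Omega)\) in the Dirichlet norm. Its minimizer \(\varphi\) is nonnegative, as comparison with \(|\varphi|\) shows. The function \(w:=1+\varphi\) is harmonic and satisfies \(a_n\partial_\nu w+Hw=0\) on \(\Sigma\). This gives the two curvature assertions.

Testing the equation with \(\varphi\), we find
\[
(a_n-\theta)\int_\Omega|\nabla\varphi|^2\le\int_\Sigma H\varphi\le\left(\int_\Sigma H\right)^{\frac12}\left(\theta\int_\Omega|\nabla\varphi|^2\right)^{\frac12}.
\]
Hence \(\int_\Omega|\nabla w|^2\) and \(\int_\Sigma Hw\) are at most \(C(n,\theta)\int_\Sigma H\). Write \(w=1+br^{2-n}+o_2(r^{2-n})\), as in \cite[Lemma~2.1]{BZ}. The mass increases by \(2b\), and the divergence theorem gives \(a_n(n-2)|\Sph^{n-1}|b=\int_\Sigma Hw\).
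\end{proof}

\subsection{Removing the arbitrary ends}

We apply Lemma~\ref{lem:robin} to a \(\mu\)-bubble in the sense of Gromov~\cite{Gromov}. The prescribed mean curvature blows up as in the shielding construction of \cite{LUY}.

\begin{proposition}\label{prop:horizon}
Let \(3\le n\le7\). There are an exterior region \(N_0\) and an asymptotically flat metric \(\tilde g\ge\hat g\) on \(N_0\) with \(R_{\tilde g}\ge0\), \(m_E(\tilde g)<1\), and minimal or empty boundary. The function \(a:=[\tilde g:\hat g]\) tends to zero at infinity, and \(\int_{\{a<1\}}|\nabla a|^2\le C\).
\end{proposition}
\begin{proof}
We work with the metric \(\gamma\) of Lemma~\ref{lem:complete}. If \(M\setminus E\) is compact, take \(N_0=M\) and \(\tilde g=\gamma\). Otherwise, fix \(r_0\) so that the coordinate spheres of radius at least \(r_0\) have \(H>0\). Let \(0\le\chi\le1\) be smooth, equal to one off \(\{r>2r_0\}\) and to zero on \(\{r\ge3r_0\}\). By completeness, there is a smooth \(d\ge0\) that vanishes on \(E\), is proper on \(M\setminus E\), and satisfies \(|\nabla d|\le1/2\). For small \(s>0\) with \(1/s\) a regular value of \(d\), set
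\[
h:=\frac{s\chi}{1-sd}\quad\text{on }\{d<1/s\},\qquad\text{so that}\qquad|\nabla h|\le\tfrac12h^2+s|\nabla\chi|.
\]

Minimize \(|\partial\Omega|+\int_\Omega h\) among sets \(\Omega\subset\{d<1/s\}\) of finite perimeter containing a neighborhood of infinity in \(E\). For small \(s\), the spheres with \(r\ge r_0\) have \(H>h\), so adding \(\{r\ge r_0\}\) to \(\Omega\) does not increase the functional. The level sets of \(d\) near \(1/s\) are barriers on the other side, since \(h\to\infty\). Thus a minimizer \(N_0\supset\{r\ge r_0\}\) exists, and its boundary \(\Sigma\) is smooth with \(H=h\); compare \cite[Proposition~2.1]{ZhuWidth}. It is connected, because deleting a bounded component lowers the functional.

Let \(\zeta\ge0\) be smooth with compact support in \(N_0\). Comparing \(N_0\) with \(N_0\setminus\{\zeta>t\}\) and integrating over \(t>0\) gives
\[
\int_\Sigma\zeta+\int_{N_0}h\zeta\le\int_{N_0}|\nabla\zeta|.
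\]
Take \(\zeta=h\varphi^2\), where \(\varphi\) is any smooth function, and use \(2h|\varphi||\nabla\varphi|\le\frac12h^2\varphi^2+2|\nabla\varphi|^2\). This yields
\[
\int_\Sigma H\varphi^2\le2\int_{N_0}|\nabla\varphi|^2+s\int_{N_0}|\nabla\chi|\varphi^2.
\]
With \(\varphi=1\), we get \(\int_\Sigma H=O(s)\). For compactly supported \(\varphi\), Hardy's inequality on \(\{r\ge r_0\}\) gives \eqref{eq:trace} with \(\theta=(2+a_n)/2\), once \(s\) is small.

Let \(w\) be given by Lemma~\ref{lem:robin}, and set \(\tilde g:=w^{4/(n-2)}\gamma\). For small \(s\), we have \(m_E(\tilde g)<1\) and \(\int|\nabla w|^2\le1\). Since \(a=\frac4{n-2}\log w+[\gamma:\hat g]\) and all three metrics are comparable on \(\{a<1\}\), the last assertion follows.
\end{proof}

We use the Riemannian Penrose inequality of Bray~\cite{Bray} and Bray--Lee~\cite{BrayLee} in the following form. Let \(3\le n\le7\), and consider a complete one-ended asymptotically flat manifold with nonnegative scalar curvature, compact minimal boundary and mass \(m\). The least area \(A\) of a hypersurface enclosing the boundary is attained by an outer-minimizing minimal hypersurface, and
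\begin{equation}\label{eq:penrose}
A\le|\Sph^{n-1}|(2m)^{\frac{n-1}{n-2}}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:systole}]
Apply \eqref{eq:penrose} to \((N_0,\tilde g)\). Since \(\tilde g\ge\hat g\), we get \(\sys_E(\hat g)\le|\Sph^{n-1}|(2\kappa)^{(n-1)/(n-2)}\) when \(\kappa=1\). By scaling, this holds for every \(\kappa>m_E(\hat g)\). Let \(\kappa\downarrow m_E(\hat g)\), for \(\hat g=\bar g\) and for \(\hat g=g\).
\end{proof}

\subsection{Harmonic coordinates in dimension three}\label{sec:harmonic}

Let \(n=3\). Denote by \(N\) the metric completion of the part of \((N_0,\tilde g)\) outside its outermost minimal surface \cite[Lemma~4.1]{HI}. Its boundary is minimal or empty, and its interior is an open subset of \(M\). By \cite[Theorem~1.2 and Section~3.2]{BKKS}, there are \(\tilde g\)-harmonic functions \(X^1,X^2,X^3\) on \(N\), with Neumann boundary conditions and \(X^a-x^a=o_1(r)\), such that
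\begin{equation}\label{eq:BKKS}
\int_N\frac{|\Hess X^a|^2}{|\nabla X^a|}\,d\mu_{\tilde g}\le16\pi m_E(\tilde g).
\end{equation}

\begin{proposition}\label{prop:harmonic}
If \(n=3\), then \(\hat g\) has a defect pair \((X,\xi)\) of energy at most \(C\), where \(X=(X^1,X^2,X^3)\). Moreover, \([X^*\Euc:\tilde g]\le\xi\) on \(\{\xi<1\}\).
\end{proposition}
\begin{proof}
On \(N\), set \(\xi:=\min\{1,[X^*\Euc:\tilde g]+[\tilde g:\hat g]\}\). The Neumann condition makes \(dX\) singular on \(\partial N\). So \(\xi=1\) near \(\partial N\), and we extend \(\xi\) by one to \(M\). On \(\{\xi<1\}\) we have \(|\nabla X^a|\le2\), and the energy bound follows from \eqref{eq:BKKS} and Proposition~\ref{prop:horizon}.
\end{proof}

\section{Excision}

Let \(X,\eta,Y\) be obtained from Lemma~\ref{lem:chart} and Proposition~\ref{prop:graphs} or~\ref{prop:harmonic}. We identify \(\{\eta<1\}\) with its image under \(Y\). Thus \(G_s:=\{\eta<s\}\), for \(s<1\), is a subset of both \(\R^n\) and \(M\), on which \(X\) is the identity. Since \(Y\) is proper on \(\{\eta\le s\}\), its boundary is the same in both spaces.

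Fix \(0<\sigma\le1/10\). We write \(C_\sigma\) for a bound of the form \(C\sigma^{-k}\), with \(C,k\) depending only on \(n\). The Sobolev and Cauchy--Schwarz inequalities on \(\R^n\) give
\begin{equation}\label{eq:sobolev}
|\{\eta\ge s\}|\le Cs^{-\frac{2n}{n-2}},\qquad\int_{\{\eta\ge s\}}|\nabla\eta|\le Cs^{-\frac n{n-2}}.
\end{equation}
By the coarea formula, we can fix a regular value \(s_*\in(1/2,1)\) such that
\begin{equation}\label{eq:coarse}
\mathcal G:=G_{s_*}\qquad\text{satisfies}\qquad|\partial\mathcal G|\le C.
\end{equation}
All later level sets are taken at generic values, so that they are smooth and transverse to the hypersurfaces already chosen and to their intersections. We round corners by passing to a thin neighborhood. This increases areas and volumes by arbitrarily small amounts.

\subsection{Diffuse and concentrated defect}

\begin{lemma}\label{lem:split}
There are a smooth compact domain \(D\subset\R^n\), possibly empty or disconnected, and points \(y_1,\ldots,y_J\), with \(1\le J\le C_\sigma\), such that
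\[
|\partial D|\le\sigma,\qquad\R^n\setminus G_{3\sigma}\subset\operatorname{int}D\cup\bigcup_jB_1(y_j).
\]
\end{lemma}
\begin{proof}
Let \(\eta_\rho\) be the mollification of \(\eta\) at scale \(\rho<1/2\), and put \(\zeta:=\eta-\eta_\rho\). Then \(\|\zeta\|_{L^2}\le C\rho\) and \(\|\nabla\zeta\|_{L^2}\le C\). Therefore
\[
\int_\sigma^{2\sigma}|\{\zeta=s\}|\,ds\le\|\nabla\zeta\|_{L^2}|\{\zeta>\sigma\}|^{1/2}\le\frac{C\rho}\sigma.
\]
Take \(\rho\) to be a small dimensional multiple of \(\sigma^3\). Then \(D:=\{\zeta\ge s\}\) has \(|\partial D|\le\sigma\) for a set of \(s\in(\sigma,2\sigma)\) of positive measure.

If \(\eta(y)\ge3\sigma\) and \(y\notin\operatorname{int}D\), then \(\eta_\rho(y)>\sigma\). At every point with \(\eta_\rho(y)>\sigma\),
\[
\int_{B_\rho(y)}\eta^{\frac{2n}{n-2}}\ge C^{-1}\sigma^{\frac{2n}{n-2}}\rho^n.
\]
By the Sobolev inequality, a maximal \(2\rho\)-separated set of such points has at most \(C_\sigma\) elements. Take these as the \(y_j\), or take one arbitrary point if there are none.
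\end{proof}

\subsection{Intrinsic distances}

The next proposition plays the role of the excision theorem of \cite{DS,Dong}. It requires neither small boundary area nor small distortion throughout the region.

\begin{proposition}\label{prop:excision}
Let \(U\) be an exterior region inside the domain of \(X\), with \(|\partial U|+\vol(U\setminus G_\sigma)\le C_\sigma\). Suppose that
\begin{equation}\label{eq:localized}
U\subset G_{3\sigma}\cup X^{-1}\Bigl(\bigcup_jB_j\Bigr)
\end{equation}
for finitely many open balls \(B_j\subset\R^n\) whose diameters sum to at most \(C_\sigma\). Then there are an exterior region \(\Omega\) inside the domain of \(X\) and an open set \(G\subset G_\sigma\cap\Omega\) such that
\[
|\partial\Omega|\le|\partial U|+\sigma,\qquad|\R^n\setminus G|+\vol(\Omega\setminus G)\le C_\sigma,
\]
and, for all \(p,q\in\Omega\),
\[
\bigl|d_\Omega(p,q)-|X(p)-X(q)|\bigr|\le3\sigma|X(p)-X(q)|+C_\sigma.
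\]
\end{proposition}
\begin{proof}
\noindent\emph{Step 1.} By \eqref{eq:sobolev}, choose \(s\in(\sigma/2,\sigma)\) with \(|\partial G_s|\le C_\sigma\). The compact set
\[
T:=\partial G_s\cup(\partial U\cap G_s)\subset\R^n
\]
has area at most \(C_\sigma\). The unbounded component of \(\R^n\setminus T\) lies in \(G_s\cap U\). Let \(\vartheta\) be a small dimensional multiple of \(\sigma^{n-1}\), and define
\[
\Phi(y):=\int_T|y-z|^{1-n}d\mathcal H^{n-1}(z),\qquad G:=\{y\notin T:\Phi(y)<\vartheta\}.
\]
The set \(F:=\R^n\setminus G\) is compact. Comparison with a ball of the same volume gives
\begin{equation}\label{eq:riesz}
\int_F|y-z|^{1-n}dy\le C|F|^{1/n}\qquad(z\in\R^n).
\end{equation}
Hence \(\vartheta|F|\le\int_F\Phi\le C_\sigma|F|^{1/n}\). It follows that \(|F|\le C_\sigma\) and \(\vol(U\setminus G)\le C_\sigma\).

Let \(y\in G\). By the area formula for radial projection, the directions of the rays from \(y\) that meet \(T\) have measure at most \(\Phi(y)<\vartheta\). Some ray therefore misses \(T\), and so \(G\subset G_s\cap U\). By \eqref{eq:riesz} in polar coordinates, there is \(L_0\le C_\sigma\), independent of \(y\), such that the directions of the rays spending length more than \(L_0\) in \(F\) also have measure at most \(\vartheta\). Call the remaining rays \emph{good}. A good ray lies in
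\[
W:=\{p\in G_\sigma\cap U:d_U(p,G)\le2L_0\}.
\]

Given distinct \(y,y'\in G\), consider the \((n-1)\)-disc of radius \(\sigma|y-y'|\) centered at their midpoint and perpendicular to \(y-y'\). The proportion of its points that lie on no good ray from \(y\) is at most \(C\vartheta\sigma^{1-n}<1/2\). The same holds for \(y'\). Hence \(y\) and \(y'\) are joined in \(W\) by two segments, of total \(\hat g\)-length at most
\begin{equation}\label{eq:broken}
e^{\sigma/2}(1+2\sigma)|y-y'|\le(1+3\sigma)|y-y'|.
\end{equation}

\smallskip\noindent\emph{Step 2.} Choose a smooth function \(d\) on \(U\) with \(|d-d_U(\cdot,G)|\le1\) and \(|\nabla d|\le2\). For \(L\ge2L_0+2\), the coarea formula gives
\[
\int_L^{2L}|\{d=t\}|\,dt\le2\vol(U\setminus G)\le C_\sigma.
\]
We can thus choose \(L\le C_\sigma\) and \(t\in(L,2L)\) with \(|\{d=t\}|\le\sigma/2\). The set \(\Omega':=\{d\le t\}\) contains \(W\), and \(|\partial\Omega'|\le|\partial U|+\sigma/2\).

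Take a finite \(1\)-net, for the distance \(d_{\Omega'}\), in the compact set \(\Omega'\setminus G\). Join each net point to \(G\) by an arc in \(U\), in general position, of length at most \(2L+2\). Let \(\Omega\) be a thin regular neighborhood of the union of \(\Omega'\) and these arcs. Since \(n\ge3\), the tubes around the arcs have arbitrarily small area. So \(\Omega\) is an exterior region with the required area and volume bounds, and each of its points is within \(d_\Omega\)-distance \(4L\) of \(G\). It still satisfies \eqref{eq:localized}, because the right side of that inclusion is open.

\smallskip\noindent\emph{Step 3.} Take a path in \(\Omega\) from \(p\) to \(q\), and project its image under \(X\) onto a line through \(X(p)\) and \(X(q)\). The balls \(B_j\) project to a set of length at most \(C_\sigma\). The part of the path not mapped into these balls lies in \(G_{3\sigma}\), where \(X\) stretches lengths by at most \(e^{3\sigma/2}\). Therefore
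\begin{equation}\label{eq:lower}
|X(p)-X(q)|\le e^{3\sigma/2}d_\Omega(p,q)+C_\sigma.
\end{equation}
For the reverse bound, choose \(y,y'\in G\) within distance \(4L\) of \(p,q\). By \eqref{eq:lower}, \(|X(p)-y|+|X(q)-y'|\le C_\sigma\). Now \eqref{eq:broken} gives \(d_\Omega(p,q)\le(1+3\sigma)|X(p)-X(q)|+C_\sigma\).
\end{proof}

\subsection{The sharp area bound}

In this subsection \(n=3\), and we work on the manifold \((N,\tilde g)\) of Section~\ref{sec:harmonic}. Since \(\tilde g\ge\hat g\), upper bounds for areas and volumes in \(\tilde g\) also hold in \(\hat g\). The set \(\mathcal B:=N\setminus\mathcal G\) is compact, with boundary \(\partial N\cup\partial\mathcal G\). On \(\overline{\mathcal G}\) we have \([\tilde g:\Euc]<1\). The Euclidean isoperimetric inequality and \eqref{eq:coarse} give an absolute constant \(C_0\) such that
\begin{equation}\label{eq:isoperimetric}
\vol(Z\cap\mathcal G)^{2/3}\le C_0\left(|\partial Z\cap\mathcal G|+1\right)
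\end{equation}
for every bounded set \(Z\subset N\) of finite perimeter.

\begin{lemma}\label{lem:bubble}
There is an exterior region \(\Omega_0\subset\operatorname{int}N\) with
\[
|\partial\Omega_0|\le16\pi+\sigma,\qquad\vol(\Omega_0\cap\mathcal B)\le C_\sigma.
\]
\end{lemma}
\begin{proof}
\noindent\emph{Step 1.} Fix an absolute constant \(C_1\ge|\partial\mathcal G|+2\), and define \(v\) by \(v^{2/3}=2C_0(C_1+1)\). Let \(0<h_0\le1/v\). Choose \(r_0\) so large that \(\{r\ge r_0\}\) lies in \(\mathcal G\), is foliated by mean convex coordinate spheres, and has \(\tilde g_{ij}\) within a factor of two of \(\delta_{ij}\). Let \(0\le h\le h_0\) be smooth, equal to \(h_0\) off \(\{r>r_0\}\) and to zero on \(\{r\ge2r_0\}\).

Minimize \(|\partial\Omega|+\int_\Omega h\) among sets \(\Omega\subset N\) with bounded complement and
\begin{equation}\label{eq:constraint}
\vol(\mathcal G\setminus\Omega)\le2v.
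\end{equation}
The perimeter includes any part on \(\partial N\). Adding \(\{r\ge2r_0\}\) to a competitor does not increase the functional, so a minimizer \(\Omega_0\) exists. Let \(\Sigma:=\partial\Omega_0\). Comparison with \(\mathcal G\) gives
\begin{equation}\label{eq:bubble-bound}
|\Sigma|+h_0\vol(\Omega_0\cap\mathcal B)\le|\partial\mathcal G|+2h_0v\le C_1.
\end{equation}

By \eqref{eq:isoperimetric}, every \(\Omega\) with bounded complement and \(|\partial\Omega|\le C_1\) satisfies \(\vol(\mathcal G\setminus\Omega)\le v\). In particular, \eqref{eq:constraint} is inactive at \(\Omega_0\). It also follows that a subset of \(\Omega_0\) with bounded complement and smaller perimeter would be a better competitor. Hence \(\Omega_0\) is connected and \(\Sigma\) is outer-minimizing. The surfaces parallel and close to \(\partial N\) have \(H<h_0\), so they keep \(\Omega_0\) away from \(\partial N\). Thus \(\Sigma\) is smooth with \(H=h\). If \(\Sigma\) is empty, the area bound is trivial.

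\smallskip\noindent\emph{Step 2.} We claim that, if \(h_0\) is below an absolute constant,
\begin{equation}\label{eq:uniform-trace}
h_0\int_\Sigma\varphi^2\le3\int_{\Omega_0}|\nabla\varphi|^2\qquad(\varphi\in C_c^\infty(\Omega_0)).
\end{equation}
Replace \(\varphi\) by \(|\varphi|\), and set
\[
U_t:=\{\varphi>t\},\qquad A(t):=|\{\varphi=t\}|,\qquad t_0:=\inf\{t\ge0:\vol(U_t\cap\mathcal G)\le v\}.
\]

For almost every \(t\in(0,t_0)\), \eqref{eq:isoperimetric} and \eqref{eq:bubble-bound} give
\[
\vol(U_t\cap\mathcal G)^{2/3}\le C_0|\{\varphi=t\}\cap\mathcal G|+\tfrac12v^{2/3}.
\]
The last term is at most half of the left side. Put \(\psi:=\min\{\varphi,t_0\}\). With norms taken over \(\Omega_0\cap\mathcal G\), Minkowski's inequality and the coarea formula yield
\[
\|\psi\|_{L^6}^4=\|\psi^4\|_{L^{3/2}}\le2C_0\|\nabla(\psi^4)\|_{L^1}\le8C_0\|\psi\|_{L^6}^3\|\nabla\varphi\|_{L^2}.
\]
Since \(\|\psi\|_{L^6}\ge t_0v^{1/6}\), it follows that
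\begin{equation}\label{eq:threshold}
t_0^2\le C\int_{\Omega_0}|\nabla\varphi|^2.
\end{equation}

For almost every \(t>t_0\), the set \(\Omega_0\setminus U_t\) satisfies \eqref{eq:constraint}, so
\[
|U_t\cap\Sigma|+\int_{U_t}h\le A(t).
\]
The relative isoperimetric inequality outside a Euclidean ball gives
\[
\vol(U_t\cap\{r>r_0\})\le Cv^{1/3}\left(A(t)+|U_t\cap\Sigma|\right)\le CA(t).
\]
Consequently \(|U_t\cap\Sigma|+h_0\vol(U_t)\le(1+Ch_0)A(t)\). Multiply by \(2(t-t_0)\) and integrate. With \(\zeta:=(\varphi-t_0)_+\), we obtain
\[
\int_\Sigma\zeta^2+h_0\int_{\Omega_0}\zeta^2\le2(1+Ch_0)\int_{\Omega_0}\zeta|\nabla\zeta|.
\]
Young's inequality now gives \(h_0\int_\Sigma\zeta^2\le(1+Ch_0)^2\int_{\Omega_0}|\nabla\varphi|^2\). Using \(\varphi^2\le2\zeta^2+2t_0^2\), \eqref{eq:bubble-bound} and \eqref{eq:threshold}, we obtain \eqref{eq:uniform-trace} with constant \(2+Ch_0\). This proves the claim.

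\smallskip\noindent\emph{Step 3.} Since \(a_3=4\) and \(\int_\Sigma H\le C_1h_0\), Lemma~\ref{lem:robin} gives a metric \(w^4\tilde g\ge\tilde g\) on \(\Omega_0\) with nonnegative scalar curvature, minimal boundary, and mass at most \(1+Ch_0\). Because \(\Sigma\) is outer-minimizing for \(\tilde g\), every enclosing surface has area at least \(|\Sigma|_{\tilde g}\) in the new metric. By \eqref{eq:penrose},
\[
|\Sigma|_{\tilde g}\le16\pi(1+Ch_0)^2.
\]
Take \(h_0\) to be a small absolute multiple of \(\sigma\). The volume bound follows from \eqref{eq:bubble-bound}.
\end{proof}

The set \(\Omega_0\cap\mathcal B\) may still contain short paths between distant points of \(\mathcal G\). Harmonicity of \(X\) allows us to cut these at small cost.

\begin{proposition}\label{prop:sharp}
There is an exterior region \(U\subset\operatorname{int}N\) that satisfies the hypotheses of Proposition~\ref{prop:excision} and has \(|\partial U|\le16\pi+5\sigma\).
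\end{proposition}
\begin{proof}
Take \(\Omega_0\) from Lemma~\ref{lem:bubble}, and \(D,y_1,\ldots,y_J\) from Lemma~\ref{lem:split}. Let \(d\) be a smooth \(1\)-Lipschitz function on \(\R^3\) that differs from \(\min_j|y-y_j|\) by at most one. Let \(L\ge3\), and set \(\mathcal B':=\mathcal B\cup(\mathcal G\cap D)\).

Test \(\Delta X^a=0\) on \(\mathcal B\) with the truncation of \(X^a-y_j^a\) to \([-3L,3L]\). The boundary term on \(\partial N\) vanishes by the Neumann condition, and so
\[
\int_{\mathcal B\cap\{|X^a-y_j^a|<3L\}}|\nabla X^a|^2\le3L\int_{\partial\mathcal G}|\nabla X^a|\le CL.
\]
Since \(\{d\le2L\}\subset\bigcup_jB_{3L}(y_j)\), summing over \(a\) and \(j\) gives
\[
\int_{\mathcal B\cap\{d\circ X\le2L\}}|\nabla X|^2\le C_\sigma L.
\]
The integral of \(|\nabla X|\) over \(\mathcal G\cap D\) is at most \(C\), by the isoperimetric inequality for \(D\). The coarea formula, the Cauchy--Schwarz inequality and the volume bound in Lemma~\ref{lem:bubble} now yield
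\[
\int_L^{2L}|\Omega_0\cap\mathcal B'\cap\{d\circ X=t\}|\,dt\le C_\sigma\sqrt L.
\]
We can therefore choose \(L\le C_\sigma\) and \(t\in(L,2L)\) for which the integrand is at most \(\sigma\).

Remove \(\mathcal B'\cap\{d\circ X>t\}\) from \(\Omega_0\). The balls \(B_1(y_j)\) lie in \(\{d\le2\}\). So, by Lemma~\ref{lem:split}, the part of \(\partial\mathcal B'\) in \(\operatorname{int}N\cap\{d\circ X\ge t\}\) lies in \(\partial D\cap\mathcal G\), and has area at most \(e\sigma\). The remaining set thus has boundary area at most \(16\pi+(2+e)\sigma\). Each point of its closure either lies in \(G_{3\sigma}\) or is mapped by \(X\) into some \(B_{3L}(y_j)\). Its volume outside \(G_\sigma\) is at most \(C_\sigma\), by \eqref{eq:sobolev} and Lemma~\ref{lem:bubble}. Round the corners and let \(U\) be the unbounded component.
\end{proof}

\section{Stability and rigidity}\label{sec:proofs}

\subsection{Proof of the main theorem}

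\begin{proof}[Proof of Theorem~\ref{thm:main}]
All assertions are invariant under scaling, so let \(\kappa=1\). Part (i) follows from Lemma~\ref{lem:chart} and Propositions~\ref{prop:graphs} and~\ref{prop:harmonic}.

For (ii), set \(\sigma:=\varepsilon/10\) and take \(D\) from Lemma~\ref{lem:split}. Let \(U\) be the unbounded component of \(\overline{\mathcal G}\setminus\operatorname{int}D\), with corners rounded. By \eqref{eq:coarse}, \(|\partial U|\le C\), independently of \(\sigma\). By \eqref{eq:sobolev}, \(\vol(U\setminus G_\sigma)\le C_\sigma\), and \eqref{eq:localized} holds with the balls \(B_1(y_j)\). Proposition~\ref{prop:excision} gives \eqref{eq:area}--\eqref{eq:volume}.

For (iii), use instead the region \(U\) of Proposition~\ref{prop:sharp}. Then \(|\partial\Omega|\le16\pi+6\sigma\le(1+\varepsilon)16\pi\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convergence}]
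Let \(\alpha:=1/(2k(n-2))\). For large \(i\), apply Theorem~\ref{thm:main} with \(\varepsilon_i:=\delta_i^\alpha\) and \(\kappa_i:=(1+\varepsilon_i)\delta_i\). This gives the area bounds, and \(\ell_i\to0\). By \eqref{eq:distance}, the maps \(X_i-X_i(p_i)\) have distortion tending to zero on balls of any fixed radius. By \eqref{eq:volume}, their images are \(C\ell_i\)-dense. By \eqref{eq:chart} and \eqref{eq:volume}, they push the volume measures forward to measures converging locally to Lebesgue measure.
\end{proof}

\begin{remark}\label{rem:optimal}
Write the Schwarzschild metric of mass \(m>0\) on \(\R\times\Sph^{n-1}\) as \(ds^2+\phi_0(s)^2g_{\Sph^{n-1}}\), with the horizon at \(s=0\). Let \(\chi\) be smooth and nondecreasing, equal to zero for \(s\le-2\) and to one for \(s\ge-1\). Define \(\phi\) by \(\phi'=\chi\phi_0'\) and \(\phi(0)=\phi_0(0)\). Then \(\phi_0(0)\le\phi\le\phi_0\) and \(\phi''\le\phi_0''\). Since \(\phi_0''>0\),
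\[
2\phi\phi''\le2\phi_0\phi_0''=(n-2)\left(1-(\phi_0')^2\right)\le(n-2)\left(1-(\phi')^2\right).
\]
Thus \(g:=ds^2+\phi^2g_{\Sph^{n-1}}\) has \(R_g\ge0\) and mass \(m\). Its second end is a cylinder, so \(\mathfrak c_E(g)=0\) and \(\bar g=g\). Projection onto the horizon does not increase area, and hence every exterior region satisfies
\[
|\partial\Omega|\ge|\Sph^{n-1}|(2m)^{\frac{n-1}{n-2}}.
\]
This shows that the exponent in \eqref{eq:area} and the constant \(16\pi\) are optimal. For any \((\eta,Y)\) as in (i), the argument for \eqref{eq:coarse} gives an exterior region with boundary area at most \(C(\int|\nabla\eta|^2)^{(n-1)/(n-2)}\). Therefore \(\int|\nabla\eta|^2\ge m/C\), and the linear rate in \eqref{eq:chart} is optimal as well.
\end{remark}

\subsection{The equality case}\label{sec:equality}

We finish by deducing the rigidity statement of \cite[Theorem~1.1]{Bi} from Theorem~\ref{thm:main}. Suppose that \(m_E(g)=2\mathfrak c_E(g)\). Apply the theorem to \(\bar g\), with \(\kappa_i,\varepsilon_i,\ell_i\to0\). Then \(|\partial\Omega_i|\to0\). The relative isoperimetric inequalities on \(E\) and on compact connected domains show that \(\vol(K\setminus\Omega_i)\to0\) for every compact \(K\subset M\).

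Fix a nearly minimizing smooth curve between two points of \((M,\bar g)\). Include it in a smooth family of curves \(c_{p,q}\), indexed by nearby endpoints, such that \((p,q,t)\mapsto c_{p,q}(t)\) is a submersion. The pairs \((p,q)\) for which \(c_{p,q}\) meets \(\partial\Omega_i\) have measure \(O(|\partial\Omega_i|)\). Hence \(d_{\Omega_i}\to d_{\bar g}\) locally in measure on \(M\times M\). By \eqref{eq:distance}, along a subsequence,
\[
|X_i(p)-X_i(q)|\longrightarrow d_{\bar g}(p,q)\qquad\text{for almost every }(p,q).
\]
By Fubini's theorem, this holds for all pairs from some countable dense set. After translations and a diagonal argument, the \(X_i\) converge on that set. The limit extends to a distance-preserving map \(X:(M,\bar g)\to\R^n\).

By invariance of domain and the Myers--Steenrod theorem, \(X\) is a smooth isometry onto an open set \(\R^n\setminus S\). The set \(X(\overline E)\) is closed and unbounded with compact boundary. It therefore contains a neighborhood of infinity, and \(S\) is compact. Finally, \(g\) is a complete scalar-flat conformal metric on \(\R^n\setminus S\). As in \cite{Bi}, Karakhanyan's theorem \cite[Theorem~1.1]{Karakhanyan} then shows that the Bessel capacity \(\operatorname{Cap}_{1+2/n,n/2}(S)\) vanishes, and hence \(\dim_{\mathcal H}S\le(n-2)/2\).

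\end{document}
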